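\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation*}{Notation}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\CC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\title[Space-filling cycles]{Space-filling cycles\\ in higher-dimensional spanning trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the random $k$-dimensional spanning tree of the cubical lattice $\Z^d$, the model behind Kirchhoff's formula for currents flowing through $k$-cells. Lyons asked for the analogs of Pemantle's connectivity theorem and of the one-end theorem in this model. The answers were known only for $k=1$ and $k=d-1$. We answer both questions, with real coefficients, for all $2\le k\le d-2$ in all sufficiently high dimensions. Almost surely, the $(k-1)$-st homology of the tree is infinite-dimensional, and so is the space of infinite $k$-cycles that the tree supports. On a torus of side $n$, with high probability, each cycle created by adding a cell to the tree either has polylogarithmic size, or contains a positive fraction of all cells and passes within distance $O(\log n)$ of every point. For a given cell, the latter has positive limiting probability. No analog of Wilson's algorithm is used. The proof rests on a determinantal inequality for fundamental cycles, a random dilution of the network, and a Peierls argument.
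\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Kirchhoff's formula represents an electric current as an average of cycles: add the edge carrying the battery to a random spanning tree, and send a unit current around the cycle that appears. Pylyavskyy, Shirokovskikh, and Skopenkov \cite{PSS} put this formula into cohomological form and interpreted it as a parafermionic observable that needs no planar embedding. They asked what such observables can say about continuum limits in higher dimensions \cite[Sec.~10]{PSS}.

For graphs, the cycle in question is a loop-erased random walk, whose continuum limit is now known to exist in every dimension \cite{Lawler,LSW,Kozma,CLS}. The cohomological language, however, offers a second dimension to vary. Currents may flow through $k$-cells rather than edges, as in lattice electromagnetism for $k=2$. The matrix-tree theorem and Kirchhoff's formula remain valid \cite{Kalai,Ly09,CCK}, and the corresponding random $k$-dimensional spanning tree $T$ of $\Z^d$ was constructed by Lyons \cite{Ly03,Ly09}. See Sec.~\ref{sec-networks}.

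Lyons raised two basic questions about its topology. First, \emph{does every finite $(k-1)$-cycle bound a finite chain in $T$?} For $k=1$, this asks whether the uniform spanning forest is connected, which holds if and only if $d\le4$ by Pemantle's theorem \cite{Pemantle}. Second, \emph{does $T$ support infinite $k$-cycles?} For $k=1$, it does not, because each component has one end \cite{Pemantle,BLPS}. Duality settles the case $k=d-1$. To our knowledge, neither question has been answered for any pair $2\le k\le d-2$. The obstacle, pointed out in \cite[Sec.~1]{Ly09}, is that random-walk constructions such as Wilson's algorithm \cite{Wilson} have no known analog.

Our main results (Theorems~\ref{th-lattice} and~\ref{th-torus} in Sec.~\ref{sec-main}) answer both questions for all but finitely many pairs $(k,d)$. For $d$ larger than an absolute constant, they supply the middle row of the following table.
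\begin{center}\smallskip
\begin{tabular}{|c|c|c|}
\hline
 & reduced homology $\widetilde H_{k-1}(T;\R)$ & $k$-cycles supported in $T$\\
\hline
$k=1$ & infinite-dimensional & $0$\\
$2\le k\le d-2$ & infinite-dimensional & infinite-dimensional\\
$k=d-1$ & $0$ & infinite-dimensional\\
\hline
\end{tabular}\smallskip
\end{center}
We also find the continuum limit of the cycle in Kirchhoff's formula on a torus. It is either a point or the whole torus. Thus in the intermediate degrees this cycle has no fractal limit like that of the loop-erased random walk. Low dimensions, including $(k,d)=(2,4)$, remain open.

The closest earlier work concerns complete simplicial complexes and local properties. Random hypertrees were studied by Kahle and Newman \cite{KN}, and their local limit was found by M\'esz\'aros \cite{Meszaros}. M\'esz\'aros and Peled \cite{MP} recently coupled determinantal trees in complexes of high degree to a model with independent choices, up to a small fraction of the cells. Such approximations do not decide our questions, because a single cell can create or destroy a large cycle. In the Linial--Meshulam complex, a gap between small and giant cycles and an abrupt appearance of a giant shadow are known \cite{ALLM,LP}; these results suggested the picture proved here. Giant cycles in a different, homological sense were studied for independent plaquette percolation in \cite{DKS}.

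The proof uses three tools:
\begin{itemize}
\item a \emph{conditioning inequality} for fundamental cycles;
\item a \emph{random dilution} of the network by local probes;
\item a \emph{Peierls argument} along the boundary of the region filled by a cycle.
\end{itemize}

The \emph{conditioning inequality} (Lemma~\ref{l-conditioning}) comes from the fact that prescribing a fundamental cycle only forces some cells to lie in the tree. So the effect of lowering conductances on the probability of this cycle is an explicit ratio of determinants. See Sec.~\ref{sec-conditioning}.

In the \emph{random dilution}, we lower the conductances on a sparse random collection of small sets, called probes. A probe touching the cycle is counted as destroying it, whereas a probe next to it makes it more likely. For $2\le k\le d-2$, the second effect wins wherever the cycle is sparse. This is where the intermediate degrees differ from $1$ and $d-1$. See Secs.~\ref{sec-probes}--\ref{sec-dilution}.

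The \emph{Peierls argument} turns this local gain into a stretched-exponential tail for finite cycles. Such a tail is incompatible with the slow decay of the current, unless some cells have no finite fundamental cycle at all. See Secs.~\ref{sec-windows}--\ref{sec-conclusion}.

\section{Networks and spanning trees}\label{sec-networks}

In this section, we recall the model and collect the facts about its kernel that we need.

\subsection{Cubical networks}

We work on the cubical complex with vertex set $\Z^d$, where $d\ge4$, or on its quotient, the \emph{torus} $(\Z/n\Z)^d$. The \emph{type} of a cell is the set of its coordinate directions. Cells of the same type are oriented in the same way. A \emph{facet} is a face of codimension one. A \emph{step} is one of the $2d$ vectors $\pm\mathbf e_1,\dots,\pm\mathbf e_d$. Fix $1\le k\le d-1$ and put $\ell:=d-k$. Unless stated otherwise, a \emph{cell} is a $k$-cell.

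A \emph{chain} is a real function on the cells of some dimension; it is \emph{finite} if its support is finite. We identify chains with cochains, so that the coboundary $\delta$ is the transpose of the boundary $\partial$. A \emph{cycle} is a chain $\gamma$, possibly infinite, with $\partial\gamma=0$.

Let $Q$ be the orthogonal projection of the square-summable $k$-chains onto the cycles, and let $Y:=1-Q$. If all conductances equal $1$, then Kirchhoff's laws say that a source voltage $\mathcal E$ produces the current $Q\mathcal E$. So $Q$ is the response matrix, as in \cite[Sec.~2]{PSS} for $k=1$. We write $Y_S$ for the principal submatrix of $Y$ indexed by a set $S$, and similarly for other matrices.

\begin{definition}[Lyons \cite{Ly03,Ly09}]
The \emph{random spanning tree} of degree $k$ is the random set $T$ of cells such that $\PP(S\subset T)=\det Y_S$ for each finite set $S$. By $H_{k-1}(T;\R)$ we mean the ordinary homology of the union of $T$ and the full $(k-1)$-skeleton.
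\end{definition}

Since $Y$ annihilates finite cycles, $T$ supports no nonzero finite cycle. On the torus, $T$ is a maximal set with this property, and its probability is proportional to the squared order of the torsion of $H_{k-1}(T;\Z)$. On $\Z^d$, its law is the limit of such measures with either free or wired boundary conditions. This law is translation invariant and has a trivial tail. See \cite[Secs.~2--4]{Ly09}.

\begin{definition}
A \emph{circuit} is an inclusion-minimal support of a nonzero finite $k$-cycle. For a cell $f\notin T$, the set $T\cup\{f\}$ contains at most one circuit, and exactly one on the torus. It is the \emph{fundamental circuit} $C_f$. For $f\in T$, we set $C_f:=\emptyset$.
\end{definition}

We use two properties of a circuit $C$. Each facet of a cell of $C$ lies in at least two cells of $C$. Also, by minimality, $C$ is connected if cells with a common facet are regarded as adjacent.

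\begin{example}
For $k=1$, the set $T$ is the uniform spanning forest of $\Z^d$. An edge $f\notin T$ has a fundamental circuit exactly when its endpoints lie in the same component.
\end{example}

The $k$-cells are in bijection with the $\ell$-cells of the dual lattice. Up to signs, this bijection interchanges $\partial$ with $\delta$, and on $\Z^d$ it interchanges $Y$ with $Q$. Hence the cells outside $T$ correspond to a random spanning tree $T^*$ of degree $\ell$; see \cite[Sec.~4]{Ly09}.

\subsection{The kernel}

On $\Z^d$, the operator $\partial\delta+\delta\partial$ acts on the cells of each fixed type as the graph Laplacian. Let $G$ be its inverse, given on each type by the lattice Green function $G(x)$. Then
\begin{equation}\label{eq-kernel}
\langle u,Yv\rangle=\langle\partial u,G\,\partial v\rangle
\end{equation}
for finite chains $u,v$. In particular, for a cell $e$ of type $I$,
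\begin{equation}\label{eq-fourier}
Y(e,e+x)=\int\cos(p\cdot x)\,\frac{\sum_{a\in I}\lambda_a}{\lambda},
\qquad \lambda_a:=2-2\cos p_a,\quad \lambda:=\sum_{a=1}^d\lambda_a,
\end{equation}
where the integral is the average over $p\in[-\pi,\pi]^d$. Thus $Y(e,e)=k/d$. The Fourier symbol of $Y$ is bounded and continuous away from $0$. The entries of $Y$ on the torus are the corresponding Riemann sums, so they converge to the entries on $\Z^d$ as $n\to\infty$.

\begin{notation*}
The symbols $O(\cdot)$ and $o(\cdot)$ refer to $d\to\infty$ and are uniform in $k$. The letters $A$ and $c$ denote positive constants depending only on $d$; they may change from line to line.
\end{notation*}

The return probability of the simple random walk on $\Z^d$ is $O(1/d)$ \cite{Montroll}. Hence
$0\le G(x)\le G(\mathbf e_1)=G(0)-\frac1{2d}=O(d^{-2})$ for $x\ne0$. If $z_J$ denotes the restriction of a chain $z$ to the cells of type $J$, then for finite chains we get
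\begin{equation}\label{eq-green}
\langle z,Gz'\rangle=\frac{\langle z,z'\rangle}{2d}+O(d^{-2})\sum_J\|z_J\|_1\|z'_J\|_1.
\end{equation}

\begin{lemma}\label{l-neighbor}
If $2\le k\le d-2$, then $|Y(e,e+s)|>1/(2d^2)$ on $\Z^d$ for each cell $e$ and step $s$.
\end{lemma}

\begin{proof}
Assume that $s=\mathbf e_1$, and put $\zeta:=\int\cos p_1\cdot\lambda_1/\lambda$. Since $\int\cos p_1=0$, we have $\int\cos p_1\cdot\lambda_a/\lambda=-\zeta/(d-1)$ for $a\ne1$. By \eqref{eq-fourier}, the entry equals $\ell\zeta/(d-1)$ or $-k\zeta/(d-1)$. The first three moments of $\lambda_1$ are $2,6,20$. By the Cauchy--Schwarz inequality,
\[
-\zeta=\frac12\int\frac{\lambda_1^2}{\lambda}-\frac1d\ge\frac{(\int\lambda_1^2)^2}{2\int\lambda_1^2\lambda}-\frac1d=\frac{18}{12d+8}-\frac1d\ge\frac1{4d}.\qedhere
\]
\end{proof}

\section{Infinite and space-filling cycles}\label{sec-main}

In this section, we state the main results. They are proved in Secs.~\ref{sec-conditioning}--\ref{sec-conclusion}.

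\subsection{Statements}

For the tree of degree $k$ on $\Z^d$ and a cell $f$, denote
\[
\theta_k:=\PP\big(\partial f\text{ is not the boundary of a finite chain supported in }T\big).
\]
This is the probability that $f\notin T$ and $f$ has no fundamental circuit. It does not depend on $f$.

\begin{theorem}\label{th-lattice}
There is an absolute constant $d_0$ such that for all $d\ge d_0$ and $2\le k\le d-2$, we have $\theta_k>0$, and almost surely on $\Z^d$:
\begin{enumerate}
\item[(a)] the space $H_{k-1}(T;\R)$ is infinite-dimensional;
\item[(b)] the space of $k$-cycles supported in $T$ is infinite-dimensional.
\end{enumerate}
A given cell lies in the support of such a cycle with probability $\theta_{d-k}>0$.
\end{theorem}

A set of cells of the torus is \emph{$L$-dense} if each point of the torus is within $\ell^\infty$-distance $L$ of it.

\begin{theorem}\label{th-torus}
Let $d\ge d_0$ and $2\le k\le d-2$. There are $A,c>0$ such that the following holds on the torus $(\Z/n\Z)^d$ for $n\ge A$.
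\begin{enumerate}
\item[(a)] For $1\le N\le cn^d$, we have $\PP(|C_f|=N)\le A\exp(-cN^{1/(2d)})$.
\item[(b)] We have $\PP(|C_f|>cn^d)\to\theta_k>0$ as $n\to\infty$.
\item[(c)] With probability tending to $1$ as $n\to\infty$, every fundamental circuit either has at most $A(\ln n)^{2d}$ cells, or has more than $cn^d$ cells and is $(A\ln n)$-dense.
\end{enumerate}
\end{theorem}

\begin{remark}
Rescale the torus by $1/n$ and condition on $f\notin T$. By Theorem~\ref{th-torus}, the set $C_f$ converges in law in the Hausdorff metric. The limit is the whole torus with probability $\theta_kd/\ell$, and a point otherwise.
\end{remark}

\subsection{Overview of the proof}

The following heuristic explains the role of $k$; it is not used in the proofs. Take $k=2$ and a sparse surface made of $N$ squares. It has at most $4N/3$ vertices. Its probability of being the fundamental circuit contains a factor of about $1/(2d)$ per square, where $2d$ is roughly the number of squares at an edge. Now delete each vertex of the lattice with a small probability $t$. The surface survives with probability at least $(1-t)^{4N/3}$. The number of squares at an edge is multiplied by $(1-t)^2$, so a surviving surface becomes $(1-t)^{-2N}$ times more likely. The product is exponentially large in $N$. Since the new probabilities still sum to at most $1$, the old ones have an exponentially small sum. For $k=1$, the two factors cancel.

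A dense circuit gains nothing in its bulk. We therefore use a nonconstant deletion rate, supported in balls that just begin to meet the dense region. Each ball gains much more than the cost of specifying its position. Only circuits that fill the whole torus escape this argument.

From now on, $2\le k\le d-2$ and $d$ is larger than a suitable absolute constant. In Secs.~\ref{sec-conditioning}--\ref{sec-peierls}, we work on a torus with $n$ large in terms of $d$.

\section{Conditioning inequality}\label{sec-conditioning}

Put $\eps:=d^{-2}$. For a set $S$ of cells, let $\Pi_S$ be the orthogonal projection onto the span of the vectors $Ye$ with $e\in S$. Then $Q+\Pi_S$ is also an orthogonal projection. For each chain $v$,
\begin{equation}\label{eq-bessel}
\sum_{e\in S}\langle Ye,v\rangle^2=\sum_{e\in S}\langle e,Y\Pi_Sv\rangle^2\le\langle v,\Pi_Sv\rangle.
\end{equation}
For a set $D$ of cells, define
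\[
R_S(D):=\frac{\det(\eps+Q+\Pi_S)_D}{\det(\eps+Q)_D}=\det\big(1+\Pi_S\,(\eps+Q)_D^{-1}\,\Pi_S\big).
\]
Here the inverse of the submatrix $(\eps+Q)_D$ is extended by zero, so that
\begin{equation}\label{eq-variational}
\langle u,(\eps+Q)_D^{-1}u\rangle=\max_{\operatorname{supp}v\subset D}\big(2\langle u,v\rangle-\langle v,Qv\rangle-\eps\|v\|^2\big).
\end{equation}
It follows that $R_S(D)$ is nondecreasing in $D$. Also,
\begin{equation}\label{eq-trace}
R_S(D)\ge1+\tr\big((\eps+Q)_D^{-1}\Pi_S\big)\ge1+\frac1{1+\eps}\sum_{g\in D}\Pi_S(g,g).
\end{equation}

\begin{notation*}
Until the end of Sec.~\ref{sec-peierls}, fix a set $F$ of $m$ cells, a cell $f\in F$, and an integer $N\ge1$. Let $\CC_N$ be the set of circuits that contain $f$ and have $N$ cells. Put
\[
p(C):=\PP(C\setminus F\subset T),\qquad \Lambda:=(4d^2N)^m.
\]
In the main case $F=\{f\}$, we have $p(C)=\PP(C_f=C)$.
\end{notation*}

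\begin{lemma}[Conditioning inequality]\label{l-conditioning}
For each set $D$ of cells,
\[
\sum_{C\in\CC_N:\ C\cap D=\emptyset}p(C)\,R_C(D)\le\Lambda.
\]
\end{lemma}

\begin{proof}
Let $S:=C\setminus F$. This set supports no nonzero cycle, so $Y_S$ is invertible. The Schur complement formula gives $\PP(S'\subset T\mid S\subset T)=\det(Y-\Pi_S)_{S'}$ for each $S'$ disjoint from $S$. Consider the positive random variable
\[
\xi:=\prod_{g\in D}\Big(1-\frac{\mathbf 1_{g\in T}}{1+\eps}\Big).
\]
Weighting by $\xi$ amounts to giving the cells of $D$ conductance $\eps/(1+\eps)$. Expanding the product, we get $\EE(\xi\mid S\subset T)=(1+\eps)^{-|D|}\det(\eps+Q+\Pi_S)_D$. The same formula with $S=\emptyset$ gives $\EE\xi$. Hence
\begin{equation}\label{eq-tilt}
p(C)R_S(D)=\EE(\xi\,\mathbf 1_{C\subset T\cup F})/\EE\xi.
\end{equation}
The difference $\Pi_C-\Pi_S$ is an orthogonal projection of rank at most $m$, and $\eps+Q+\Pi_S\ge\eps$. Thus $R_C(D)\le(1+d^2)^mR_S(D)$.

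The cycles supported in $T\cup F$ form a space of dimension at most $m$. A set of cells with this property contains at most $(N+1)^m$ circuits with $N$ cells. Indeed, if $C_0$ is one of them, then each other one omits a cell of $C_0$. Deleting that cell lowers the dimension, and the bound follows by induction on $m$. Summing \eqref{eq-tilt} over $C$ proves the lemma.
\end{proof}

\section{Probes}\label{sec-probes}

In this section, we estimate $R_C(D)$ for a single small set $D$ next to $C$.

A \emph{shape} is a set $D$ of cells contained in $[-2,2]^d$. Its translates $D_x:=D+x$ by vertices $x$ are called \emph{probes}. For a shape $D$ and a circuit $C$, denote
\[
U=U(C):=\{x:D_x\cap C\ne\emptyset\}.
\]
A \emph{system of weights} consists of numbers $w_x(s)=w_x(-s)\ge0$, where $x\in U$ and $s$ is a step. For $y\notin U$, we then write
\[
W(y):=\sum_{x\in U\text{ adjacent to }y}w_x(y-x).
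\]

\begin{proposition}\label{prop-probes}
There are numbers $K\in[d,e^d]$ and $\kappa>0$ with $\kappa\ln K=o(1)$, and a family of at most $2^d$ shapes with at most $K$ cells each, such that the following holds. Every cell lies in a translate of one of the shapes. For each of the shapes and each circuit $C$, there is a system of weights with
\begin{equation}\label{eq-weights}
d^{-8}\le w_x(s)\le\kappa,\qquad \sum_sw_x(s)=1.1,\qquad R_C(D_y)\ge1+1.01\,W(y)
\end{equation}
for all $x\in U$ and $y\notin U$. The numbers $K,\kappa$ and the shapes depend only on $k$ and $d$.
\end{proposition}

The essential point is that $1.1>1$. We use one construction for $\ell\ge d^{4/5}$ and another for $\ell<d^{4/5}$. All the estimates below come from evaluating $Y$ on explicit test chains. For given $d$, there are finitely many of these up to translation. We evaluate them on $\Z^d$ with room to spare, so the estimates also hold on the torus for large $n$.

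\subsection{Stars of faces}

Let $\ell\ge d^{4/5}$ and $j:=\min(k,\lceil d^{2/3}\rceil)$. For each type of $(k-j)$-cells, take one cell $\tau$ of this type containing the origin. The corresponding shape is the set of all $k$-cells containing $\tau$. It has at most $K:=(2d)^j$ cells, and the translates of these shapes cover all cells. Put $\kappa:=d^{-4/5}$.

\begin{lemma}\label{l-stars}
For each of these shapes and each circuit $C$, there is a system of weights with $w_x(s)\le\kappa$, $\sum_sw_x(s)=1.15$, and $R_C(D_y)\ge1+W(y)$ for $y\notin U$.
\end{lemma}

\begin{proof}
Call a $(k-1)$-cell $\sigma$ \emph{occupied} if it is a facet of a cell of $C$. For each occupied $\sigma$, fix two cells of $C$ containing it. Call a step \emph{free} for $\sigma$ if it is normal to both of them. At least $2(\ell-1)$ steps are free. For a cell $g$, let $\mu(g)$ be the number of ways to write $g=\sigma+[0,s]$ with $\sigma$ occupied and $s$ free for $\sigma$. We claim that
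\begin{equation}\label{eq-diagonal}
\Pi_C(g,g)\ge(1-o(1))\frac{\mu(g)}{d(2k+1)}.
\end{equation}

Assume that $\mu:=\mu(g)>0$. Take the two fixed cells at each of the $\mu$ facets $\sigma$ in question. Each of them has the form $e=\sigma+[0,s']$ with $s'$ normal to $g$, so these $2\mu$ cells are distinct. Orient them so that $\langle\partial e,\partial g\rangle=1$. Let $u$ be their sum and $z:=\partial u$. Then $\langle z,\partial g\rangle=2\mu$.

Let us bound $\|z\|^2$. We have $\|\partial e\|^2=2k$, and $\langle\partial e,\partial e'\rangle=1$ for the two cells at the same $\sigma$. Suppose that cells $e,e'$ at different facets of $g$ have a common facet. Then they have the same step $s'$, so $g,e,e'$ are facets of the cube $g+[0,s']$. Orient the cube so that $g$ enters its boundary with coefficient $1$. Since $\partial\partial=0$, both $e$ and $e'$ enter with coefficient $-1$, and then $\langle\partial e,\partial e'\rangle=-1$. Therefore
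\[
\|z\|^2\le2\mu(2k+1).
\]

Next we bound the error terms in \eqref{eq-green}. Let $I$ be the type of $g$. Each cell of $u$ has a type $(I\setminus\{b\})\cup\{a\}$ with $b\in I$ and $a\notin I$, and each $b$ occurs for at most four cells. Such a cell can have a facet of type $J$ only if $b\in I\setminus J$ and $|I\setminus J|\le2$. Hence $\|z_J\|_1\le16$ for all $J$. Moreover, $\|z\|_1\le4\mu k$ and $\sum_{J\subset I}\|z_J\|_1\le4\mu$. By \eqref{eq-kernel} and \eqref{eq-green},
\[
\langle g,Yu\rangle=(1+O(1/d))\frac{\mu}{d},\qquad \langle u,Yu\rangle\le(1+O(1/d))\frac{\mu(2k+1)}{d}.
\]
The vector $Yu$ lies in the range of $\Pi_C$, so $\Pi_C(g,g)\ge\langle g,Yu\rangle^2/\langle u,Yu\rangle$. This proves \eqref{eq-diagonal}.

Now let $x\in U$. Some cell of $C$ contains $\tau+x$. It has $j$ facets containing $\tau+x$, and each of them lies in a further cell of $C$. We get $j+1$ distinct cells of $C$, each having $j$ facets that contain $\tau+x$. Two cells share at most one facet. So the set $\mathcal F_x$ of occupied $(k-1)$-cells containing $\tau+x$ has at least $j(j+1)/2$ elements. Put
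\[
w_x(s):=\frac{0.99}{d(2k+1)}\,\#\{\sigma\in\mathcal F_x: s\text{ is free for }\sigma\}.
\]
If $y=x+s$, then each $\sigma$ counted here contributes to $\mu(g)$ for the cell $g=\sigma+[0,s]\in D_y$. The pair $(g,\sigma)$ determines $s$. Thus \eqref{eq-trace} and \eqref{eq-diagonal} give $R_C(D_y)\ge1+W(y)$. Further,
\[
\sum_sw_x(s)\ge0.99\cdot\frac{j(j+1)}{2k+1}\cdot\frac{\ell-1}{d}.
\]
If $j=k$, then the right side is at least $0.99\cdot\frac65-o(1)$, because $k\ge2$. If $j<k$, then it is at least a constant times $d^{2/15}$. In both cases, the sum exceeds $1.15$. Each weight is at most a fraction $1/(2\ell-2)$ of the sum. It remains to scale the weights down for each $x$.
\end{proof}

\subsection{Balls in the dual lattice}

Let $\ell<d^{4/5}$ and $r:=\lceil d^{9/10}\rceil$. In this subsection only, we pass to the dual lattice and identify its vertices with the original ones by a shift through $(\frac12,\dots,\frac12)$. A circuit $C$ becomes the support of an $\ell$-cochain $\psi$ with $\delta\psi=0$. Formula \eqref{eq-kernel} now holds for $Q$ in place of $Y$, and $Q(e,e)=\ell/d$.

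We use a single shape: the set of all $\ell$-faces of all $r$-cells containing the origin. It has at most $K:=(6d)^r$ elements, and its translates cover all cells. Put $\kappa:=1/d$.

\begin{lemma}\label{l-balls}
The conclusion of Lemma~\ref{l-stars} holds for this shape.
\end{lemma}

\begin{proof}
For each $x\in U$, fix an $r$-cell $P_x\ni x$ having a face in $C$. Put $w_x(s):=0.6/d$ if $s$ is normal to $P_x$, and $w_x(s):=0$ otherwise. The sum of these weights is $1.2-o(1)$, so it suffices to prove that $R_C(D_y)\ge1+W(y)$ and then scale them down.

Fix $y\notin U$ and put $h:=r+1-\ell$. Let $x=y-s$ contribute to $W(y)$. Consider the $(r+1)$-cell $P:=P_x+[0,s]$ and its vertex $\bar y$ opposite to $y$. Each $\ell$-face of $P$ not containing $\bar y$ belongs to $D_y$. So all faces of $P$ that belong to $C$ contain $\bar y$; we call them \emph{rim cells}. There is at least one, say $e$. It lies in exactly $h$ faces $P_1,\dots,P_h$ of $P$ of dimension $\ell+1$. Since $\delta\psi=0$, each $P_a$ contains a further rim cell. Thus $P$ has more than $h$ rim cells.

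A rim cell determines $P$, because $\bar y$ is its farthest vertex from $y$. Each $P$ arises from at most $r+1$ vertices $x$. Since $h/(r+1)=1-o(1)$, by \eqref{eq-bessel} and \eqref{eq-trace} it suffices to show that each rim cell $e$ satisfies
\begin{equation}\label{eq-rim}
\langle Ye,(\eps+Q)_{D_y}^{-1}Ye\rangle\ge0.9/d.
\end{equation}

We have $Ye=-Qe$ on $D_y$. By \eqref{eq-variational}, for any $v$ supported in $D_y$, the left side of \eqref{eq-rim} is at least
\begin{equation}\label{eq-test}
Q(e,e)-\langle e-v,Q(e-v)\rangle-\eps\|v\|^2.
\end{equation}
Orient $P_a$ so that $\partial P_a=e+\alpha_a+\beta_a$. Here $\alpha_a$ consists of the other $\ell$ facets containing $\bar y$, and $\beta_a$ consists of the remaining $\ell+1$ facets. Take $v:=-\frac1h\sum_a\beta_a$. It is supported in $D_y$, and $\|v\|^2=(\ell+1)/h\le1$. We have
\[
z:=\partial(e-v)=-\frac1h\sum_{a=1}^h\partial\alpha_a.
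\]
Each $\partial\alpha_a$ has at most $2\ell^2$ nonzero coefficients, all equal to $\pm1$. Exactly $\ell$ of them sit on facets of $e$, namely, on those containing $\bar y$. The remaining ones sit on different cells for different $a$. Hence $\|z\|^2\le\ell+2\ell^2/h$ and $\|z\|_1\le2\ell^2$.

For each of the $\ell$ types $J$ of facets of $e$, we have $\|z_J\|_1\le2$. Any other type receives contributions from at most two cells of a single $\alpha_a$, so $\|z_J\|_1\le4/h$. Thus $\sum_J\|z_J\|_1^2\le4\ell+8\ell^2/h$. Since $\ell=o(h)$, formula \eqref{eq-green} gives $\langle z,Gz\rangle\le(1+o(1))\ell/(2d)$. So \eqref{eq-test} is at least $(1-o(1))\ell/(2d)$. As $\ell\ge2$, we get \eqref{eq-rim}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-probes}]
In both cases, $d\le K\le e^d$ and $\kappa\ln K=o(1)$. Denote by $w'$ and $W'$ the weights given by Lemma~\ref{l-stars} or~\ref{l-balls} and their sums. It remains to make all the weights positive.

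Let $x\in U$ and $y=x+s\notin U$. Take $e\in C\cap D_x$. Then $e+s\in D_y$, so \eqref{eq-bessel}, \eqref{eq-trace}, and Lemma~\ref{l-neighbor} give $R_C(D_y)\ge1+d^{-5}$. Set
\[
w_x(s):=\frac{1.1-2d^{-7}}{1.15}\,w'_x(s)+d^{-8}.
\]
The first two conditions in \eqref{eq-weights} hold. If $y\notin U$ has a neighbor in $U$, then
$1.01\,W(y)\le0.97\,W'(y)+0.03\,d^{-5}\le R_C(D_y)-1$. Otherwise, $W(y)=0$.
\end{proof}

\section{Random dilution}\label{sec-dilution}

In this section, we add up the gains of many probes. Fix one of the shapes, and fix a system of weights satisfying \eqref{eq-weights} for each circuit. For a function $t$ on the vertices, define
\[
\Phi_t(C):=\sum_{y\notin U}t(y)W(y)-\sum_{x\in U}t(x).
\]
This expression is linear in $t$. Put $\eta:=K^{-20}$.

\begin{lemma}[Dilution]\label{l-dilution}
For each function $t$ with values in $[0,1]$,
\[
\sum_{C\in\CC_N}p(C)\,e^{\eta\Phi_t(C)}\le\Lambda.
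\]
\end{lemma}

\begin{proof}
Take a Poisson process on the vertices with intensity $\eta t$, and let $\mathcal D$ be the union of the probes at its points. Apply Lemma~\ref{l-conditioning} to $\mathcal D$ and average. It remains to show, for each fixed $C$, that
\begin{equation}\label{eq-dilution}
\ln\EE\big(R_C(\mathcal D)\mathbf 1_{\mathcal D\cap C=\emptyset}\big)\ge\eta\Phi_t(C).
\end{equation}

Put $\varphi:=1.01\,W$ outside $U$. By \eqref{eq-weights}, the nonzero values of $\varphi$ lie in $[d^{-8},d]$. Consider a second Poisson process with intensity $q:=\eta t(1+\varphi)$ outside $U$ and $q:=0$ on $U$. Its relative entropy with respect to the first one is
\[
\sum_{y\notin U}\big(q(y)\ln(1+\varphi(y))-\eta t(y)\varphi(y)\big)+\eta\sum_{x\in U}t(x).
\]
By Jensen's inequality, the left side of \eqref{eq-dilution} is at least $\EE_q\ln R_C(\mathcal D)$ minus this entropy.

Let $y_1,y_2,\dots$ be those points of the second process at which $\varphi>0$, listed with multiplicity. We claim that
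\begin{equation}\label{eq-additive}
\ln R_C(\mathcal D)\ge\sum_i\ln(1+\varphi(y_i))-\sum_{i\ne i'}a(y_i,y_{i'}),
\end{equation}
where
\[
a(y,y'):=d\,\mathbf 1_{D_y\cap D_{y'}\ne\emptyset}+d^4\sum_{g\in D_y,\ g'\in D_{y'}}(Q+\Pi_C)(g,g')^2.
\]
Since $R_C$ is nondecreasing, we may keep only those probes $D_{y_i}$ that are disjoint from all the other $D_{y_{i'}}$. The first term of $a$ pays for the discarded ones. Let $D'$ be the union of the kept probes.

By Fischer's inequality, $\det(\eps+Q)_{D'}$ is at most the product of the determinants of its diagonal blocks, which correspond to the probes. Write $(\eps+Q+\Pi_C)_{D'}=E_0+E_1$, where $E_0$ is the block-diagonal part. For $0\le\vartheta\le1$, we have $E_0+\vartheta E_1\ge\eps$. The function $\ln\det(E_0+\vartheta E_1)$ has zero derivative at $\vartheta=0$, and its second derivative is at least $-\eps^{-2}\tr E_1^2$. So $\ln\det(E_0+E_1)\ge\ln\det E_0-d^4\tr E_1^2$. Together with \eqref{eq-weights}, this proves \eqref{eq-additive}.

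Each cell lies in at most $K$ probes, and each row of the projection $Q+\Pi_C$ has norm at most $1$. Hence $\sum_{y'}a(y,y')\le2d^4K^2$. Where $\varphi>0$, we have both $q\le2d\eta$ and $q\le2d^8\eta t\varphi$. So the expectation of the last sum in \eqref{eq-additive} is
\[
\sum_{y,y':\ \varphi(y),\varphi(y')>0}q(y)q(y')a(y,y')\le8d^{13}K^2\eta^2\sum_{y\notin U}t(y)\varphi(y)\le8K^{-5}\eta\sum_{y\notin U}t(y)\varphi(y).
\]
The expectation of the first sum in \eqref{eq-additive} cancels the logarithmic terms of the entropy. Since $1.01(1-8K^{-5})\ge1$, we get \eqref{eq-dilution}.
\end{proof}

\section{Sparse circuits and critical balls}\label{sec-windows}

In this section, we find functions $t$ for which $\Phi_t(C)$ is large. Put
\[
M:=K^{50},\qquad \rho:=d^9.
\]
Since $d$ is large, $\kappa\le\kappa\ln M\le1/400$.

\begin{definition}
A \emph{center} is a point of the finer torus $(\frac1d\Z/n\Z)^d$. In particular, each vertex is a center. Two centers are \emph{neighbors} if their Euclidean distance is $1/d$. Let $B(z)$ be the open Euclidean ball of radius $\rho$ around a center $z$. For a given circuit, the center $z$ is \emph{heavy} if $|U\cap B(z)|>M$, and \emph{light} otherwise. A light center with a heavy neighbor is \emph{critical}.
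\end{definition}

We use the following standard bound: \emph{a finite nonempty set $V\subset\Z^d$ spans at most $|V|\ln|V|$ edges.} Indeed, let $\pi_a$ be the projection along $\mathbf e_a$. There are at most $|V|-|\pi_aV|$ edges in direction $a$. By the Loomis--Whitney inequality $\prod_a|\pi_aV|\ge|V|^{d-1}$ \cite{LW}, their total number is at most $d|V|(1-|V|^{-1/d})\le|V|\ln|V|$.

\begin{lemma}\label{l-sparse}
If at most $|U|/d$ vertices of $U$ are heavy, then $\Phi_t(C)\ge0.08\,|U|$ for $t\equiv1$.
\end{lemma}

\begin{proof}
A $d$-cell contains at most $M$ light vertices of $U$, because it lies in the ball around any of them. Each vertex lies in $2^d$ such cells and each edge in $2^{d-1}$. So the light vertices of $U$ span at most $2|U|\ln M$ edges. At most $2|U|$ edges meet the heavy vertices of $U$. By \eqref{eq-weights}, the sum $\sum_{y\notin U}W(y)$ equals $1.1\,|U|$ minus at most $2\kappa$ for each edge spanned by $U$. Thus $\Phi_t(C)\ge(0.1-4\kappa\ln M-4\kappa)|U|$.
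\end{proof}

\begin{lemma}\label{l-critical}
If $z$ is critical, then $\eta\Phi_t(C)\ge d^{12}$ for $t(x)=t_z(x):=\max(0,1-|x-z|^2/\rho^2)$.
\end{lemma}

\begin{proof}
Write $\Phi_t(C)=\Gamma-L$, where
\[
\Gamma:=\sum_{x\in U}\ \sum_{s:\ x+s\notin U}w_x(s)\,t(x+s),\qquad L:=\sum_{x\in U}t(x).
\]

First we compare $\Gamma$ with $L$. Let $V:=U\cap B(z)$, so that $|V|\le M$. For $x\in V$, we have $t(x+s)+t(x-s)\ge2t(x)-2\rho^{-2}$. This remains true if both terms on the left are truncated at $2t(x)$. Since the weights are symmetric,
\[
\sum_sw_x(s)\min\big(t(x+s),2t(x)\big)\ge1.1\,(t(x)-\rho^{-2}).
\]
Sum over $x\in V$. The terms with $x+s\notin U$ add up to at most $\Gamma$. The other terms add up to at most $4\kappa\sum\min(t(x),t(x'))$, where the sum is over the edges $xx'$ spanned by $V$. Applying the bound on the number of edges to each set $V\cap\{t>\vartheta\}$ and integrating over $\vartheta$, we see that the last sum is at most $L\ln M$. Therefore
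\begin{equation}\label{eq-gain}
\Gamma\ge1.05\,L-1.1\,M\rho^{-2}.
\end{equation}

Now we show that $\Gamma+L$ is large. As $z$ has a heavy neighbor, more than $M$ vertices $x\in U$ satisfy $|x-z|<\rho+1/d$. From such a vertex, make a step towards $z$ along the coordinate in which $x$ and $z$ differ most (any step if $x=z$). The resulting vertex $x^*$ satisfies
\[
|x^*-z|^2\le|x-z|^2-2|x-z|/\sqrt d+1\le\rho^2-\rho/\sqrt d.
\]
So $t(x^*)\ge1/(\rho\sqrt d)$. If $x^*\notin U$, then the step contributes at least $d^{-8}t(x^*)$ to $\Gamma$. If $x^*\in U$, then $t(x^*)$ is a term of $L$, and it arises from at most $2d$ vertices $x$. Hence $d^8(\Gamma+L)\ge M/(\rho\sqrt d)$. Combining this with \eqref{eq-gain}, we get
\[
\Gamma-L=\tfrac1{41}(\Gamma+L)+\tfrac{40}{41}(\Gamma-1.05\,L)\ge\Big(\frac{\sqrt d}{41}-1.1\Big)Md^{-18}\ge Md^{-18}.
\]
Finally, $\eta M=K^{30}\ge d^{30}$.
\end{proof}

\section{Peierls argument}\label{sec-peierls}

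In this section, we turn the local gains into a global bound. All distances here are $\ell^\infty$-distances.

We need one fact about boundaries, due to Tim\'ar \cite[Lemma~2]{Timar}. Let $H\subset\Z^d$ be a connected set, finite or infinite, and let $b\notin H$. Consider the vertices outside $H$ that are adjacent to $H$ and can be joined to $b$ by a path avoiding $H$. Then these vertices form a set that is connected by moves of $\ell^\infty$-length $1$.

\begin{proposition}\label{prop-peierls}
There are $A,c>0$, depending only on $d$, with the following properties.
\begin{enumerate}
\item[(a)] If $N\le cn^d$, then $\sum_{C\in\CC_N}p(C)\le A\Lambda\exp(-cN^{1/(2d)})$.
\item[(b)] For any $N$, the sum of $p(C)$ over those $C\in\CC_N$ that are not $(A\ln n)$-dense is at most $A\Lambda\big(\exp(-cN^{1/(2d)})+n^{-10d}\big)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We call the sum of $p(C)$ over a class of circuits its \emph{mass}.

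\emph{Step 1: sparse circuits.} For each $C\in\CC_N$, the translates of some shape cover at least $2^{-d}N$ cells of $C$. For this shape,
\[
e^{-2d}N\le2^{-d}N/K\le|U|\le KN.
\]
There are at most $2^d$ shapes, so we may fix the shape and consider only the circuits satisfying these inequalities. By Lemmas~\ref{l-dilution} and~\ref{l-sparse}, those for which at most $|U|/d$ vertices of $U$ are heavy have mass at most $\Lambda e^{-cN}$. So from now on we assume that there are at least $e^{-3d}N$ heavy vertices.

\emph{Step 2: clusters.} Call a set of centers \emph{separated} if all its pairwise distances exceed $2\rho$. For a separated set $Z$, the functions $t_z$ with $z\in Z$ have disjoint supports. Applying Lemmas~\ref{l-dilution} and~\ref{l-critical} to their sum, we get
\begin{equation}\label{eq-mass}
\operatorname{mass}\{C:\text{all centers in $Z$ are critical}\}\le\Lambda\exp(-d^{12}|Z|).
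\end{equation}

Given $C$, join two critical centers if their distance is at most $2\rho$, and call the resulting components \emph{clusters}. Choose a maximal separated subset $Z_i$ of each cluster and a \emph{root} $z_i\in Z_i$. Number the clusters so that the sizes $\nu_i:=|Z_i|$ are nonincreasing. The union of the sets $Z_i$ is separated, and each $Z_i$ is connected by moves of length at most $6\rho$. The $i$-th cluster lies within distance $6\rho\nu_i$ of $z_i$. Let $\Omega_i$ be the cube of points within distance $7\rho\nu_i$ of $z_i$. Note that each heavy or critical center is within distance $2\rho$ of the midpoint of a cell of $C$.

\emph{Step 3: the cubes $\Omega_i$ cover all heavy centers or all light centers.} Assume that a heavy center $a$ and a light center $b$ are both uncovered. Then $7\rho\nu_i<n/2$ for all $i$. Lift everything to $\frac1d\Z^d$, and let $H$ be the component of $a$ in the set of heavy centers. Let $\Sigma$ be the boundary set from Tim\'ar's lemma. It consists of critical centers, and each path from $b$ to $a$ meets it. By the lemma, $\Sigma$ projects into a single cluster. Since $6\rho\nu_i<3n/7$, it lies in a single lift of a single cube $\Omega_i$. But $a$ and $b$ can be joined outside this lift, a contradiction.

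Put $A_0:=e^{3d}(15\rho)^d$. Say that $C$ \emph{has a large boundary} if
\begin{equation}\label{eq-large}
\sum_i\nu_i^d\ge N/A_0.
\end{equation}
The cube $\Omega_i$ contains at most $(15\rho\nu_i)^d$ vertices. So if the cubes cover all heavy centers, then $C$ has a large boundary. The same holds if they cover all light centers and $N\le cn^d$. Indeed, there are at most $(2\rho+1)^dKN$ heavy vertices, so for small $c$ there are at least $N$ light ones.

\emph{Step 4: circuits with a large boundary.} For such a circuit, there is $j\le N$ with
\[
\nu_j^d\ge\frac{1}{2A_0}\sqrt{N/j}.
\]
If there are at least $N$ clusters, then take $j=N$. Otherwise, this follows from \eqref{eq-large} and $\sum_{i\le N}i^{-1/2}\le2\sqrt N$. Put $Z:=Z_1\cup\dots\cup Z_j$ and $\nu:=|Z|\ge j\nu_j$. We have $N/j\le4A_0^2\nu_j^{2d}$ and $\ln A_0=O(d\ln d)$. Therefore
\begin{equation}\label{eq-nu}
\nu\ge\big(N/(4A_0^2)\big)^{1/(2d)},\qquad j\ln(N/j)\le d^2\nu.
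\end{equation}

Let us count the sets $Z$ that can arise for given $j$ and $\nu$. Since $C$ is connected, there is a walk of length at most $2N$ that starts at $f$ and visits all cells of $C$. Each root is within distance $2\rho$ of this walk. So the roots can be visited in some order, starting from a fixed vertex of $f$, by $j$ moves of total length at most $5\rho N$. After multiplication by $d$, these moves form a vector in $\Z^{dj}$ of $\ell^1$-norm at most $5d^2\rho N$. By \eqref{eq-nu}, the number of such vectors is at most
\[
2^{dj}\binom{5d^2\rho N+dj}{dj}\le(30\,d\rho N/j)^{dj}\le e^{2d^3\nu}.
\]
Given the roots, explore $Z$ by breadth-first search with moves of length at most $6\rho$. There are at most $\Delta:=(13d\rho)^d$ moves from each center. The exploration is encoded by a binary word of length $\Delta\nu$ with at most $\nu$ ones. So there are at most $(e\Delta)^\nu\le e^{d^2\nu}$ outcomes.

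Summing over $j\le\nu$, we get at most $e^{d^4\nu}$ sets $Z$ of size $\nu$. By \eqref{eq-mass} and \eqref{eq-nu}, the circuits with a large boundary have mass at most $A\Lambda\exp(-cN^{1/(2d)})$. This proves~(a).

\emph{Step 5: the remaining circuits.} For these, the cubes cover all light centers. Put $\nu:=\lceil\ln n\rceil$. If $\nu_1\ge\nu$, then $Z_1$ has a subset of size $\nu$ that is connected by moves of length at most $6\rho$. By the same exploration, the torus has at most $(dn)^de^{d^2\nu}$ such sets. By \eqref{eq-mass}, these circuits have mass at most $\Lambda n^{-10d}$. If $\nu_1<\nu$, then each light center is within distance $7\rho\nu$ of a root. Thus every center is within distance $7\rho\nu+2\rho$ of $C$, and $C$ is $(A\ln n)$-dense. This proves~(b).
\end{proof}

\section{Proof of the main theorems}\label{sec-conclusion}

In this section, we play Proposition~\ref{prop-peierls} against the slow decay of the current.

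Fix $F$ and $N$, and let $n\to\infty$. Circuits are connected, so for large $n$ the set $\CC_N$ is the same on the torus and on $\Z^d$. The probabilities $p(C)$ converge. Hence on $\Z^d$, for all $N$ and all finite sets $F\ni f$,
\begin{equation}\label{eq-tail}
\sum_{C\in\CC_N}\PP(C\setminus F\subset T)\le A(4d^2N)^{|F|}\exp(-cN^{1/(2d)}).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th-lattice}]
\emph{Positivity of $\theta_k$.} Assume that $\theta_k=0$. Then, up to a null set, the event $f\notin T$ is the disjoint union of the events $E_C:=\{C\setminus\{f\}\subset T\}$ over all circuits $C\ni f$. For a cell $g\ne f$, we get
\begin{align*}
Y(f,g)^2&=\PP(f\notin T,\ g\in T)-\PP(f\notin T)\,\PP(g\in T)\\
&=\sum_{C\ni f}\PP(E_C)\big(\PP(g\in T\mid E_C)-Y(g,g)\big)\le\sum_{C\ni f,g}\PP(E_C).
\end{align*}
The inequality holds because for $g\notin C$ the difference in parentheses is $-\Pi_{C\setminus\{f\}}(g,g)\le0$. A circuit containing $f$ and $f+x$ has at least $\|x\|_\infty$ cells. So \eqref{eq-tail} shows that $Y(f,f+x)$ is absolutely summable over $x\in\Z^d$. By \eqref{eq-fourier}, the function $\sum_{a\in I}\lambda_a/\lambda$ then extends continuously to $p=0$. This is impossible, since it equals $1$ on some coordinate axes and $0$ on the others. Thus $\theta_k>0$.

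\emph{Part (a).} Fix $m$, and let $F$ consist of the cells $f_i:=f+iL\mathbf e_1$ for $i=1,\dots,m$. By tail triviality, the probability that all the classes $[\partial f_i]\in H_{k-1}(T;\R)$ are nonzero tends to $\theta_k^m$ as $L\to\infty$.

Suppose that they are nonzero but linearly dependent. Then $T\cup F$ contains a circuit. This circuit meets $F$. It cannot meet $F$ in a single cell $f_i$, since then $[\partial f_i]=0$. So it has at least $L$ cells. By \eqref{eq-tail}, the probability of this tends to $0$ as $L\to\infty$.

Hence $\dim H_{k-1}(T;\R)\ge m$ with positive probability. This event is translation invariant, so it has probability $1$.

\emph{Part (b).} In the dual lattice, a $k$-cycle supported in $T$ becomes an $\ell$-cochain $\psi$ with $\delta\psi=0$ that vanishes on $T^*$. Since $\R^d$ is contractible, the formula $\partial u\mapsto\langle\psi,u\rangle$ identifies the $\ell$-cochains satisfying $\delta\psi=0$ with the linear functionals on the finite $(\ell-1)$-cycles. So the cycles supported in $T$ form the dual space of $H_{\ell-1}(T^*;\R)$. It is infinite-dimensional by part~(a) in degree $\ell$. Finally, some such cycle is nonzero on a cell $e$ if and only if the boundary of the dual cell has nonzero class in $H_{\ell-1}(T^*;\R)$. This has probability $\theta_\ell$.
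\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-torus}]
Take $F=\{f\}$, so that $p(C)=\PP(C_f=C)$ and $\Lambda=4d^2N$. Part~(a) is Proposition~\ref{prop-peierls}(a), after a change of constants.

For part~(b), write
\[
\PP(|C_f|>cn^d)=\PP(f\notin T)-\sum_{1\le N\le cn^d}\PP(|C_f|=N).
\]
Each term converges to its value on $\Z^d$, and part~(a) gives a summable bound that is uniform in $n$. So the limit is $\theta_k$.

Part~(c) follows from part~(a) and Proposition~\ref{prop-peierls}(b) by a union bound over $f$ and $N$, each of which takes at most $2^dn^d$ values.
\end{proof}

\section{Open problems}

\textbf{Low dimensions.} The constant $d_0$ given by our proof is very large, and we have not tried to optimize it. We conjecture that Theorems~\ref{th-lattice} and~\ref{th-torus} hold whenever $2\le k\le d-2$. The first case is $k=2$, $d=4$, where the two questions of Lyons are equivalent by duality. Lemma~\ref{l-conditioning} and the argument of Sec.~\ref{sec-conclusion} work in every dimension. High dimension enters through the estimates of Secs.~\ref{sec-probes}--\ref{sec-windows}.

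\textbf{Growth of homology.} Consider the subspace of $H_{k-1}(T;\R)$ spanned by the cycles in a box of side $L$. Its dimension is at most a constant times $L^{d-1}$ \cite[Sec.~4]{Ly09}, and tends to infinity by Theorem~\ref{th-lattice}. We expect $L^{d-1}$ to be the true order in the intermediate degrees.

\textbf{Coefficients.} Theorem~\ref{th-torus} describes the support of a fundamental cycle. For $k=1$, all nonzero coefficients of this cycle are $\pm1$, but in the intermediate degrees they can be other rational numbers. It would be interesting to know whether the coefficients of a space-filling cycle are spread over the torus or concentrated on a small part of it.

\end{document}
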